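\documentclass[11pt, reqno]{amsart}

\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\usepackage[shortlabels]{enumitem}
\usepackage[margin = 1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\cov}{cov}

\title{Grid structure for sets with few distinct distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
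Erd\H{o}s asked whether $n$ points in the plane that determine $O(n/\sqrt{\log n})$ distinct distances must resemble a lattice, and in particular whether some line contains polynomially many of them. We prove that any set of $n$ points with $o(n/\log\log n)$ distinct distances is, after a rotation, contained in a grid $X \times \lambda X$ with \[\abs{X + X} \leq n^{1/2 + o(1)}.\] Consequently, the richest line contains $n^{1/2 + o(1)}$ of the points. The previous bounds in Erd\H{o}s's problem were $\Omega(\log n)$ and $O(n^{13/16 + \eps})$.

The main new tool is a logarithm-free form of the Guth--Katz bound, which takes both orientation-preserving and orientation-reversing motions into account.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

For a finite set $\cP \subseteq \RR^2$, let $\Delta(\cP)$ be the set of distances between its points. Erd\H{o}s \cite{Erd46} observed that a $\sqrt{n} \times \sqrt{n}$ piece of $\ZZ^2$ determines only $O(n/\sqrt{\log n})$ distances. Guth and Katz \cite{GK15} proved that any $n$ points determine $\Omega(n/\log n)$ distances.

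Far less is known about the sets that come close to the minimum. Call a set of $n$ points \emph{near-optimal} if it determines $O(n/\sqrt{\log n})$ distances. Erd\H{o}s \cite{Erd86} asked whether extremal sets have lattice structure. As a test case, he asked whether some line contains $\Omega(n^{1/2})$ of the points, or at least $n^c$ of them for a constant $c > 0$. Even the weaker question has remained open (see \cite{BRNW26}). The best known lower bound for near-optimal sets is $\Omega(\log n)$; see the survey \cite{She14}, and \cite{LSdZ16} for related results.

In a lattice, no line is much richer than $n^{1/2}$ either. The first upper bound of this kind, with exponent $7/8$, is due to Sheffer, Zahl, and de Zeeuw \cite{SZdZ16}, and Raz, Roche-Newton, and Sharir \cite{RRNS15} lowered the exponent to $43/52$. Das, Pohoata, and Sheffer \cite{DPS24} deduced the current record from their expansion bounds for sets with small sumset.

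\begin{theorem}[Das--Pohoata--Sheffer]\label{thm:dps}
If a set of $n$ points determines at most $n/5$ distances, then for every $\eps > 0$, each line contains $O(n^{13/16 + \eps})$ of the points.
\end{theorem}

\subsection{Our structural result}

We show that a set with few distances is a dense subset of a rectangular grid, and that the sides of this grid are additively structured.

\begin{theorem}\label{thm:main}
Let $\cP \subseteq \RR^2$ be a set of $n$ points with $\abs{\Delta(\cP)} = o(n/\log\log n)$. Then there are a set $X \subseteq \RR$ and a number $\lambda > 0$ such that, after a rotation, \[\cP \subseteq X \times \lambda X \quad \text{and} \quad \abs{X} \leq \abs{X + X} \leq n^{1/2 + o(1)}.\]
\end{theorem}

Here $\lambda X = \{\lambda x \mid x \in X\}$. Explicitly, for every $\eps > 0$ there is $c > 0$ such that when $n$ is large and $\abs{\Delta(\cP)} \leq cn/\log\log n$, the conclusion holds with exponent $1/2 + \eps$.

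\begin{remark}
The hypothesis covers all near-optimal sets. It cannot be relaxed to $\abs{\Delta(\cP)} = O(n)$, as equally spaced points on a line show. We do not know whether $o(n)$ suffices.
\end{remark}

\subsection{Applications to heavy lines and circles}

Theorem \ref{thm:main} determines the exponent of the richest line.

\begin{corollary}\label{cor:lines}
Let $\cP$ be as in Theorem \ref{thm:main}. Then $\cP$ is covered by $n^{1/2 + o(1)}$ parallel lines, so some line contains at least $n^{1/2 - o(1)}$ points of $\cP$. Moreover, every line contains at most $n^{1/2 + o(1)}$ points of $\cP$, and every circle contains at most $n^{1/3 + o(1)}$.
\end{corollary}

This answers the weaker of Erd\H{o}s's two questions for every $c < 1/2$. It answers the stronger one up to a factor of $n^{o(1)}$, which our method does not remove. It also replaces the exponent in Theorem \ref{thm:dps} with the optimal one, under a hypothesis that is stronger by a factor of about $\log\log n$.

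\subsection{Applications to additive structure and expansion}

Katz asked whether near-optimal sets have large additive energy (see \cite[Problem 34]{She14}). The energy $E(\cP)$ counts solutions to $p_1 + p_2 = p_3 + p_4$ in $\cP$, and is at most $n^3$.

\begin{corollary}\label{cor:energy}
Let $\cP$ be as in Theorem \ref{thm:main}. Then $\abs{\cP + \cP} \leq n^{1 + o(1)}$ and $E(\cP) \geq n^{3 - o(1)}$.
\end{corollary}

For $\cP = A \times A$, this is a statement about the polynomial $f(x, y, z, w) = (x - y)^2 + (z - w)^2$. Improving on Hanson \cite{Han16} and Roche-Newton \cite{RN16}, Pohoata \cite{Poh16} showed that if $\abs{f(A, A, A, A)} = O(\abs{A}^2)$, then $\abs{A - A} \leq \abs{A}^{12/7 + o(1)}$. At the price of a doubly logarithmic factor, we get the best possible exponent.

\begin{corollary}\label{cor:expansion}
Fix $\eps > 0$. If $A \subseteq \RR$ satisfies $\max\{\abs{A + A}, \abs{A - A}\} \geq \abs{A}^{1 + \eps}$, then \[\abs{f(A, A, A, A)} = \Omega\left(\frac{\abs{A}^2}{\log\log\abs{A}}\right).\]
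\end{corollary}

\subsection{Overview of techniques}

Two segments of equal length are related by one orientation-preserving motion and one orientation-reversing motion. Suppose these motions map $k$ and $k'$ points of $\cP$ into $\cP$. For $n$ Gaussian integers in a disc, two such segments typically have vectors $\alpha\beta$ and $\ol{\alpha}\beta$. Then $k$ is about $n/\abs{\alpha}^2$ and $k'$ is about $n/\abs{\beta}^2$, so $kk'$ is about $n$. The logarithm in the Guth--Katz bound comes from the possible scales of $k$.

We first show that this is the only way for many scales to contribute: when there are many equal distances, $kk'$ cannot typically be much smaller than $n$. The proof combines the degree reduction of Guth and Katz with a multiplicity estimate from Lewko's recent proof of the Szemer\'edi--Trotter theorem \cite{Lew26}.

Next we restrict to short segments, in the spirit of the proximity method of Solymosi and Zahl \cite{SZ24}. We cut $\cP$ into blocks of slightly more than $n/k$ nearby points. Between two blocks the orientation-preserving motions are poor, so the orientation-reversing ones must be nearly as rich as possible. This gives the blocks additive structure and makes them approximate mirror images of each other. We then pass both properties from the blocks to a large part of $\cP$. Doing this for both orientations produces an approximate group with a mirror symmetry, and such a group is essentially a Cartesian product.

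Section \ref{sec:prelims} collects the tools we use, and Section \ref{sec:outline} states the three main lemmas. They are proved in Sections \ref{sec:poor}--\ref{sec:extend}. We deduce Theorem \ref{thm:main} in Section \ref{sec:conclusion}, and the corollaries in Section \ref{sec:additional}.

\section{Preliminaries}\label{sec:prelims}

We identify $\RR^2$ with $\CC$, and call a complex number of modulus $1$ a \emph{rotation}. We write $\ol{X}$ for the complex conjugate of a set $X$. For a positive integer $j$, we write $jX$ for the $j$-fold sumset; all other multiples of sets are dilates. We let $E(X, Y)$ count solutions to $x - x' = y - y'$ with $x, x' \in X$ and $y, y' \in Y$, and set $E(X) = E(X, X)$. Logarithms are base $2$, and the constants in $O(\cdot)$ and $\Omega(\cdot)$ in the proofs are absolute.

All objects depend on $n \to \infty$. We also use a parameter $m \leq n$ with $\log n = m^{o(1)}$. We write $x \lesssim y$ for $x \leq m^{o(1)}y$, and $x \approx y$ for $x \lesssim y \lesssim x$. Every hidden factor is bounded by a fixed power of finitely many previously fixed quantities of size $m^{o(1)}$, so our estimates are uniform over blocks, radii, and rotations. A \emph{large parameter} is a quantity $t = m^{o(1)}$ that exceeds every fixed power of the hidden factors not depending on $t$.

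\subsection{Motions and incidence bounds}

A \emph{direct motion} is a map $z \mapsto \zeta z + w$, and a \emph{reverse motion} is a map $z \mapsto \zeta\ol{z} + w$. In both cases $\zeta$ is a rotation, called the \emph{linear part}. An \emph{arrow} is a pair $(p, q) \in \CC^2$, and a motion \emph{contains} it if it maps $p$ to $q$. A \emph{coincidence} is an ordered pair of arrows $(p, q)$, $(p', q')$ with $\abs{p - p'} = \abs{q - q'} \neq 0$. Each coincidence lies in exactly one direct motion and one reverse motion. We let $\cQ(\cL)$ be the number of coincidences in a set of arrows $\cL$.

In the framework of Elekes and Sharir \cite{ES11}, as set up in \cite{GK15}, the direct motions other than translations form a copy of $\RR^3 = \CC \times \RR$. Those containing $(p, q)$ form the line \[\ell_{pq} = \{(\tfrac{1}{2}(p + q) + \tfrac{1}{2}ih(p - q), h) \mid h \in \RR\}.\] Distinct lines with the same $p$, or the same $q$, are skew. We can always ignore translations by first multiplying every $q$ by one generic rotation. The following statements are in \cite[Theorems 1.2 and 4.5, Section 2]{GK15}. A point is \emph{$k$-rich} if it lies on at least $k$ of the lines.

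\begin{theorem}[Guth--Katz]\label{thm:gk}\leavevmode
\begin{enumerate}[(a)]
\item Any $L$ lines in $\RR^3$ with $O(L^{1/2})$ in each plane or regulus have $O(L^{3/2}k^{-2})$ points that are $k$-rich, for $2 \leq k \leq L^{1/2}$.
\item Any $L$ lines in $\RR^3$ with at most $M$ in each plane have $O(L^{3/2}k^{-2} + LMk^{-3} + Lk^{-1})$ points that are $k$-rich, for $k \geq 3$.
\item If a regulus contains seven lines $\ell_{pq}$ with the same $p$, then all lines in one of its rulings have the form $\ell_{pq}$ with this $p$.
\item If $\abs{P}, \abs{Q} \leq n$ and $k \geq 2$, then $O(n^3k^{-2})$ motions contain at least $k$ arrows of $P \times Q$. In particular, $\cQ(P \times Q) = O(n^3\log n)$.
\end{enumerate}
\end{theorem}

Part (d) follows for both kinds of motions by applying the usual statement to $P \cup Q$ and $\ol{P} \cup Q$.

\subsection{Approximate groups}

A \emph{$K$-approximate group} is a finite symmetric subset $H$ of a group, containing the identity, such that $H^2$ is covered by $K$ translates of $H$. We use Tao's version of the Balog--Szemer\'edi--Gowers theorem \cite[Section 5]{Tao08}.

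\begin{theorem}[Balog--Szemer\'edi--Gowers, Tao]\label{thm:bsg}
Let $X$ be a finite subset of a group with at least $\abs{X}^3/K$ solutions to $x_1x_2^{-1} = x_3x_4^{-1}$, where $K \geq 2$. Then there are a $K^{O(1)}$-approximate group $H$ and an element $g$ with $\abs{H} \leq K^{O(1)}\abs{X}$ and $\abs{X \cap gH} \geq K^{-O(1)}\abs{X}$.
\end{theorem}

Applying this repeatedly, and removing $X \cap gH$ each time, gives a decomposition.

\begin{fact}\label{fact:decomp}
Let $X \subseteq \CC$ have at most $N$ points, and let $t \geq 2$. Then $X$ can be partitioned into a remainder $X_0$ with $E(X_0) \leq N^3/t$ and at most $t^{O(1)}$ pieces. Each piece lies in a translate of a $t^{O(1)}$-approximate group whose size is between $t^{-O(1)}N$ and $t^{O(1)}N$.
\end{fact}

A \emph{near-group} is an $m^{o(1)}$-approximate group in $\CC$ or $\CC^2$ of size $n^{O(1)}$. We write $X \prec Y$ if $X$ is covered by $\lesssim 1$ translates of $Y$, and $X \sim Y$ if $X \prec Y \prec X$. Let $\cov(X, r)$ be the least number of discs of radius $r$ that cover $X$, and define \[X \wedge Y = 2X \cap 2Y \quad \text{and} \quad X[r] = \{z \in 2X \mid \abs{z} \leq r\}.\] Near-groups behave like subgroups in the following standard sense.

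\begin{fact}\label{fact:calc}
Let $X$ and $Y$ be near-groups.
\begin{enumerate}[(a)]
\item The sets $X + Y$, $X \wedge Y$, and $X[r]$ are near-groups, and these operations respect $\prec$. If $W \prec X$ and $W \prec Y$, then $W \prec X \wedge Y$. If $W \prec X$ and $\cov(W, r) \lesssim 1$, then $W \prec X[r]$.
\item We have $\abs{X + Y}\abs{X \wedge Y} \approx \abs{X}\abs{Y}$, $E(X, Y) \approx \abs{X}\abs{Y}\abs{X \wedge Y}$, and $\cov(X, r)\abs{X[r]} \approx \abs{X}$.
\item If a translate of $X$ and a translate of $Y$ share $\gtrsim \abs{X}$ points, then $X \prec Y$.
\end{enumerate}
\end{fact}

Parts (a) and (b) come from the observation that two points of $(x + X) \cap (y + Y)$ differ by an element of $X \wedge Y$, and its analog with a disc in place of $Y$. Part (c) is Ruzsa's covering lemma. See \cite[Chapter 2]{TV06}. We will use Fact \ref{fact:calc} freely.

\begin{lemma}\label{lem:rot}
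Let $Z$ be a finite set of rotations, and let $X, Y \subseteq \CC$ have size $n^{O(1)}$. Then \[\sum_{\zeta \in Z} E(X, \zeta Y) \lesssim \abs{Z}\abs{X}\abs{Y} + (\abs{X}\abs{Y})^{3/2}.\] In particular, if $X$ and $Y$ are near-groups, then $\sum_{\zeta \in Z} \abs{X \wedge \zeta Y} \lesssim \abs{Z} + (\abs{X}\abs{Y})^{1/2}$.
\end{lemma}

\begin{proof}
The first term counts solutions to $x - x' = \zeta(y - y')$ with $x = x'$. In any other solution, $\abs{x - x'} = \abs{y - y'} \neq 0$ and the four points determine $\zeta$. By Cauchy--Schwarz, there are at most $\cQ(X \times X)^{1/2}\cQ(Y \times Y)^{1/2}$ such solutions. Now apply Theorem \ref{thm:gk}(d).
\end{proof}

\subsection{Multiplicities along parallel lines}

The following is a variant of Lewko's multiplicity lemma \cite{Lew26}.

\begin{lemma}\label{lem:mult}
Let $f \in \CC[x, y]$ have degree at most $a$ in $x$ and at most $b$ in $y$. Let $(x_i, y_i)$ be distinct points, at most $\kappa$ of which share any first coordinate. Suppose that $f(x, y_i)$ is not identically zero and has a root of order $o_i$ at $x_i$. Then $\sum_i (o_i - b) \leq 2ab + \kappa a$.
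\end{lemma}

\begin{proof}
Factor $f$ into irreducibles. Factors involving only $y$ contribute nothing to $\sum_i o_i$, and those involving only $x$ contribute at most $\kappa a$. There are at most $b$ other factors, counted with multiplicity. Let $h$ be one of them, with degrees $a_h$ and $b_h$. If $h(x, y_i)$ has a root of order $o$ at $x_i$, then the coprime polynomials $h$ and $\partial_x h$ have intersection multiplicity at least $o - 1$ at $(x_i, y_i)$. By B\'ezout's theorem in $\mathbb{P}^1 \times \mathbb{P}^1$, these multiplicities sum to at most $2a_hb_h$. Summing over $h$ proves the lemma.
\end{proof}

\section{Outline of the proof}\label{sec:outline}

Let $P, Q \subseteq \CC$ have at most $n$ points each, and let $\cL \subseteq P \times Q$. Our first lemma removes the logarithm from Theorem \ref{thm:gk}(d) for coincidences whose two motions are jointly poor.

\begin{lemma}\label{lem:poor}
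Let $\mu \leq n^{1/2}$ be a positive integer. Call a coincidence in $\cL$ \emph{poor} if its direct motion contains at most $\mu$ arrows of $\cL$ and its reverse motion contains at most $n/\mu$ arrows of $\cL$. Then there are $O(n^3)$ poor coincidences.
\end{lemma}

We use this to find near-groups for which Lemma \ref{lem:rot} is sharp. We say that near-groups $A, A' \subseteq \CC$ form a \emph{tight pair} if $\abs{A} \approx \abs{A'} \approx n$ and there is a set $Z$ of $\approx m$ rotations with \[\abs{A \wedge \zeta^{-1}A'} \gtrsim n/m \quad \text{for all } \zeta \in Z.\]

\begin{lemma}\label{lem:tight}
Suppose that $\cQ(\cL) = \omega(n^3\log\log n)$, and assign a rotation $\varphi(p, q)$ to each arrow of $\cL$. Then there are $m \leq n$ with $\log n = m^{o(1)}$, a tight pair $(A, A')$, a radius $\rho$, and a rotation $\xi$ such that:
\begin{enumerate}[(i)]
\item $\abs{A[\rho]} \approx m$ and $A'[\rho] \sim \xi\ol{A[\rho]}$;
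\item some translate of $A \times A'$ contains $\gtrsim n^2$ arrows $(p, q) \in \cL$ with $\varphi(p, q) \neq \pm\xi$.
\end{enumerate}
\end{lemma}

The function $\varphi$ will let us obtain two different symmetries by applying the lemma twice. Condition (i) says that $A$ and $A'$ are mirror images near the origin. The last lemma extends this to all of $A$ and $A'$.

\begin{lemma}\label{lem:extend}
If a tight pair $(A, A')$ satisfies condition (i), then $A'$ is covered by $n^{o(1)}$ translates of $\xi\ol{A}$.
\end{lemma}

We prove Lemma \ref{lem:poor} in Section \ref{sec:poor}, Lemma \ref{lem:tight} in Sections \ref{sec:blocks} and \ref{sec:global}, and Lemma \ref{lem:extend} in Section \ref{sec:extend}.

\section{An upper bound on poor coincidences}\label{sec:poor}

In this section, we prove Lemma \ref{lem:poor}. Join two arrows of $\cL$ by an edge if they form a poor coincidence. Suppose for contradiction that there are at least $2Tn^3$ edges, where $T$ is a large absolute constant.

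\subsection{Choosing a sample}

Repeatedly delete vertices of degree less than $Tn$. At least $Tn^3$ edges survive. Write the number of remaining vertices as $wn$, so that $T^{1/2}\mu \leq (Tn)^{1/2} \leq w \leq n$.

Sample each remaining vertex independently with probability $T^{-1/2}w/n$. The expected size of the sample is $T^{-1/2}w^2$, and each vertex $\ell$ has at least $T^{1/2}w$ sampled neighbors in expectation. Sort the neighbors of $\ell$ into classes according to the reverse motion they share with $\ell$. Each class has at most $n/\mu$ members. Call a neighbor \emph{crowded} if more than $w/\mu$ other members of its class are sampled. By Markov's inequality this has probability at most $T^{-1/2}$, and it is independent of whether the neighbor itself is sampled.

Call $\ell$ \emph{good} if it has at least $\frac{1}{2}T^{1/2}w$ uncrowded sampled neighbors. By the inequalities of Chebyshev and Markov, each vertex is good with probability at least $0.9$. So we can fix a sample of size at most $10T^{-1/2}w^2$ for which at least $wn/2$ vertices are good.

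\subsection{An auxiliary polynomial}

Let $D = \lfloor w/20 \rfloor$. Consider polynomials $F(x, r, s, y, e)$ of degree at most $D$ in each of $x$, $r$, $s$ and at most $\mu$ in each of $y$, $e$. For an arrow $\ell = (p, q)$, define \[F_\ell(x, y, \tau) = F(x,\ q + px - y\tau,\ \ol{p} + \ol{q}x + \tau,\ y,\ p + \ol{q}y).\] The coefficient of $\tau^j$ in $F_\ell$ has degree at most $3D$ in $x$ and at most $2\mu + j$ in $y$. So the condition $\tau^{8\mu} \mid F_\ell$ amounts to $O(D\mu^2)$ linear equations in the more than $D^3\mu^2$ coefficients of $F$. Since $T$ is large, some nonzero $F$ satisfies this condition for every sampled arrow.

\begin{claim}\label{claim:spread}
We have $\tau^{2\mu} \mid F_\ell$ for every good arrow $\ell$.
\end{claim}

\begin{proof}
Otherwise $F_\ell = \tau^jf(x, y) + (\text{higher powers of } \tau)$ with $j < 2\mu$ and $f \neq 0$. The degrees of $f$ are at most $3D$ in $x$ and $4\mu$ in $y$.

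Let $\ell' = (p', q')$ be a sampled neighbor of $\ell = (p, q)$. Put $u = p - p'$, $v = q - q'$, $x_0 = -v/u$, and $y_0 = -v/\ol{u}$. Then $-x_0$ and $-y_0$ are the linear parts of the direct and reverse motions containing $\ell$ and $\ell'$. Since $\abs{u} = \abs{v}$, we have \[v + ux = u(x - x_0), \qquad \ol{u} + \ol{v}x = \ol{v}(x - x_0), \qquad u = -y_0\ol{v}.\] It follows that \[F_\ell(x, y_0, \tau) = F_{\ell'}(x, y_0, \tau + \ol{v}(x - x_0)),\] which is divisible by $(\tau + \ol{v}(x - x_0))^{8\mu}$. Different neighbors with the same $(x_0, y_0)$ have different values of $v$, so these factors are coprime to each other and to $\tau$. Thus, if $i$ sampled neighbors give the point $(x_0, y_0)$, then $f(x, y_0)$ is divisible by $(x - x_0)^{8\mu i}$.

At most $4\mu$ values of $y_0$ make $f(x, y_0)$ vanish identically. Each accounts for at most $2w/\mu$ uncrowded sampled neighbors, so at least $(\frac{1}{2}T^{1/2} - 8)w$ others remain. At most $\mu$ neighbors share a value of $x_0$. Lemma \ref{lem:mult} now gives \[4\mu(\tfrac{1}{2}T^{1/2} - 8)w \leq 24D\mu + 3D\mu,\] which is false for large $T$.
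\end{proof}

\subsection{Proof of Lemma \ref{lem:poor}}

Divide $F$ by the largest possible power of $x$ and set $x = 0$. Then divide by the largest possible power of $y$ and set $y = 0$. These operations preserve the divisibility in Claim \ref{claim:spread}. We obtain a nonzero polynomial $G(r, s, e)$ with \[\tau^{2\mu} \mid G(q, \ol{p} + \tau, p) \quad \text{for every good arrow } (p, q).\] At least $w/2 - D$ points $p$ belong to more than $D$ good arrows $(p, q)$. For these $p$, the divisibility holds for every $q \in \CC$.

Fix $q_0$ such that $G(q_0, s, e) \neq 0$. Apply Lemma \ref{lem:mult} to this polynomial at the points $(\ol{p}, p)$, with $\kappa = 1$, omitting the at most $\mu$ values of $p$ for which $G(q_0, s, p)$ vanishes identically. This gives \[(w/2 - D - \mu)\mu \leq 2D\mu + D.\] So $w/2 \leq 4D + \mu \leq w/5 + T^{-1/2}w$, a contradiction. \qed

\section{Additive structure inside blocks}\label{sec:blocks}

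In this section, we begin the proof of Lemma \ref{lem:tight}.

\subsection{Choosing the scale}

Write $\cQ(\cL) = Kn^3$, and let $\eta = (K^{-1}\log\log n)^{1/2} = o(1)$. For a direct motion $g$, let $k(g)$ be the number of arrows of $\cL$ that it contains, so $\cQ(\cL) = \sum_g k(g)(k(g) - 1)$. By Theorem \ref{thm:gk}(d), each dyadic range of $k(g)$ contributes $O(n^3)$. So for a small constant $c$, the motions with $2^{cK} \leq k(g) \leq 2^{-cK}n$ contribute at least half of the sum.

For these motions, the values of $\log(n/k(g))$ are covered by $O(\eta^{-1}\log\log n)$ intervals $[l, (1 + \eta)l]$ with $cK \leq l \leq \log n$. Choose the interval that contributes the most, and set $m = 2^l$. We get a set $\Gamma$ of direct motions with
\begin{equation}\label{eqn:window}
\frac{n}{m^{1 + \eta}} \leq k(g) \leq \frac{n}{m} \quad \text{for } g \in \Gamma, \qquad \sum_{g \in \Gamma} k(g)^2 = \omega(n^3), \qquad \abs{\Gamma} \lesssim nm^2.
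\end{equation}
Note that $\log n = m^{o(1)}$ and $m^\eta \to \infty$. Set \[N = \min\{n, \lceil m^{1 + 2\eta} \rceil\} \approx m, \qquad J = n/N \approx n/m, \qquad \mu = \lceil N/m \rceil \lesssim 1.\] Then $k(g)/J \geq \min\{2^{cK}, m^\eta\} \to \infty$ for $g \in \Gamma$.

\subsection{Cutting into blocks}

Choose axes so that no two points of $P$ share a coordinate. Around each point of $P$, take the smallest closed axis-parallel square centered there that contains at least $N$ points of $P$. It contains at most $N + 3$ points. By the Besicovitch covering theorem for squares \cite[Chapter 1]{dG75}, some of these squares cover $P$ with overlap $O(1)$. There are $O(J)$ of them. (If $\abs{P} < N$, use a single square.) Assigning each point to one such square partitions $P$ into \emph{blocks}. Do the same for $Q$. By comparing areas, we see that
\begin{equation}\label{eqn:fat}
\text{a disc of radius $O(s)$ meets $O(1)$ squares of side at least $s$.}
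\end{equation}

If a motion $g$ has an arrow from a block $B \subseteq P$ to a block $B' \subseteq Q$, then the image of the square of $B$ meets the square of $B'$. Charge the pair to the smaller square. By \eqref{eqn:fat}, the arrows of $g$ lie in only $O(J)$ products $B \times B'$.

Call a coincidence \emph{local} if its arrows lie in one set $\cL \cap (B \times B')$, and its direct motion belongs to $\Gamma$ and contains at most $\mu$ arrows of that set.

\begin{claim}\label{claim:local}
There are $\omega(J^2N^3)$ local coincidences.
\end{claim}

\begin{proof}
Let $h(g)$ be the number of arrows of $g$ in those sets $\cL \cap (B \times B')$ where $g$ has more than $\mu$ arrows. Applying Theorem \ref{thm:gk}(d) to each pair of blocks and summing dyadically gives $\sum_g h(g) = O(J^2N^3/\mu) = O(n^2m)$. Hence $\sum_{g \in \Gamma} k(g)h(g) = O(n^3)$. By Cauchy--Schwarz, for some constant $C$ the number of local coincidences is at least \[\sum_{g \in \Gamma} \left(\frac{(k(g) - h(g))^2}{CJ} - k(g)\right) \geq \frac{1}{CJ}\sum_{g \in \Gamma} \left(\tfrac{1}{2}k(g)^2 - 2k(g)h(g)\right) = \omega\left(\frac{n^3}{J}\right).\qedhere\]
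\end{proof}

\subsection{Removing degenerate coincidences}

Fix blocks $B$ and $B'$. Consider a local coincidence between them, with first arrow $(p, q)$ and reverse motion $\tilde{g}$. We discard it in any of the following cases:
\begin{enumerate}[(1)]
\item $\tilde{g}$ contains at most $N/\mu$ arrows of $B \times B'$;
\item the linear part of $\tilde{g}$ is $\pm\varphi(p, q)$;
\item some circle through $p$ has at least $N^{4/5}$ points of $B$ that $\tilde{g}$ maps into $B'$.
\end{enumerate}

Case (1) removes $O(N^3)$ coincidences by Lemma \ref{lem:poor}. Afterwards only $\lesssim m$ reverse motions remain, by Theorem \ref{thm:gk}(d). Case (2) removes $O(N^3)$, since the first arrow leaves two choices for $\tilde{g}$.

For case (3), call a circle \emph{heavy} for a block if it has at least $N^{4/5}$ points of that block. A block has $O(N^{1/5})$ heavy circles, so $O(N^{2/5})$ of its points lie on two of them. There are $\lesssim mN^{7/5} = o(N^3)$ remaining coincidences in which $p$ or $q$ is such a point. Otherwise, $\tilde{g}$ maps the center of the unique heavy circle through $p$ to the center of the one through $q$. Then $(p, q)$ determines $\tilde{g}$, so case (3) also removes $O(N^3)$ coincidences.

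Each pair of blocks has $\lesssim m^3$ coincidences in total. So by Claim \ref{claim:local}, there are $\gtrsim J^2$ pairs of blocks with $\gtrsim m^3$ surviving local coincidences each. Call these pairs \emph{rich}.

\subsection{Finding a common linear part}

We need a form of Elekes's theorem on very rich linear maps \cite{Ele97}.

\begin{lemma}\label{lem:elekes}
Suppose that $\gtrsim m$ reverse motions each contain $\gtrsim m$ arrows of $B \times B'$. Then $\gtrsim m$ of them have the same linear part, or $\gtrsim m$ of them contain a common arrow $(a, b) \in \CC^2$.
\end{lemma}

\begin{proof}
Replacing $B$ with $\ol{B}$, we may treat the motions as direct. By Cauchy--Schwarz, there are $\gtrsim m^2$ pairs $(g, h)$ of them for which $hg^{-1}$ contains $\gtrsim m$ arrows of $B' \times B'$. By Theorem \ref{thm:gk}(d), there are $\lesssim m$ values of $g$, and $\lesssim m$ such values of $hg^{-1}$. So Theorem \ref{thm:bsg} places $\gtrsim m$ of the motions in one set $gH$, where $H$ is an $m^{o(1)}$-approximate group of direct motions with $\abs{H} \approx m$.

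If the elements of $H$ commute, then they are all translations or have a common fixed point, and we are done. Otherwise $H^4$ contains a nontrivial commutator, which is a translation. Let $Z$ be the set of linear parts in $H$, and let $T_j \subseteq \CC$ be the set of translations in $H^j$. Then $\abs{H} \leq \abs{Z}\abs{T_2}$, and conjugating the commutator gives $\abs{T_6} \geq \abs{Z}$. Thus $\abs{T_6} \gtrsim m^{1/2}$.

For fixed $j$, the set $H^j$ is covered by $\lesssim 1$ translates of $H$, so $T_j \prec T_2$. Hence $T_6$ is a near-group, and $\zeta T_6 \subseteq T_8 \prec T_6$ for all $\zeta \in Z$. Lemma \ref{lem:rot} gives $\abs{Z}\abs{T_6} \lesssim \abs{Z} + \abs{T_6}$. So $\abs{Z} \lesssim 1$, and the first alternative holds.
\end{proof}

In a rich pair, $\gtrsim m$ reverse motions contain $\gtrsim m^2$ surviving coincidences each. Apply Lemma \ref{lem:elekes} to them.

Suppose that $\gtrsim m$ of them map $a$ to $b$. Then the surviving coincidences have $\gtrsim m^2$ distinct first arrows $(p, q)$ with $\abs{p - a} = \abs{q - b}$, coming from these motions. Only $O(N^{19/10})$ such arrows have at most $N^{9/10}$ points of $B'$ on the circle through $q$ centered at $b$. The others use $O(N^{1/10})$ radii. By case (3), each motion supplies fewer than $N^{4/5}$ of them per radius. So there are $\lesssim m^{19/10}$ arrows in total, a contradiction.

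Therefore each rich pair has a rotation $\xi$ and $\gtrsim m^3$ surviving coincidences with
\begin{equation}\label{eqn:xi}
q' - q = \xi\ol{u}, \quad \text{where } u = p' - p.
\end{equation}

\subsection{Pieces and flags}

Let $t$ be a large parameter. At most $O(N^3/t)$ solutions of \eqref{eqn:xi} have a vector $u$ with fewer than $N/t$ representations in $B - B$. Discard them. The remaining vectors $u$ lie in a set of size $O(tN)$ that depends only on $B$. The direct motion of a solution has linear part $\xi\ol{u}/u$.

Next apply Fact \ref{fact:decomp} to every block. For $X \subseteq B$ and $X' \subseteq B'$, Cauchy--Schwarz bounds the number of solutions of \eqref{eqn:xi} with $p \in X$ and $q \in X'$ by \[O(N^{3/2}E(X', \xi\ol{X})^{1/2}) = O(N^{3/2}E(X)^{1/4}E(X')^{1/4}).\] So the remainders contribute negligibly. Some pieces $\pi \subseteq B$ and $\pi' \subseteq B'$ account for $\gtrsim m^3$ of our coincidences, and then $E(\pi', \xi\ol{\pi}) \gtrsim m^3$. We say that $\pi$ and $\pi'$ are \emph{linked}.

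For each of these coincidences, record its direct motion and first arrow as a \emph{flag} $(g, p, q)$. A flag is recorded at most $\mu$ times. We have arrived at the following structure.
\begin{itemize}
\item There are $\lesssim J$ pieces. Each piece $\pi$ lies in a translate of a near-group $U_\pi$ with $\abs{U_\pi} \approx m$. Each piece $\pi \subseteq P$ also has a set $\Sigma_\pi$ of $\lesssim m$ rotations.
\item There are $\gtrsim J^2$ linked pairs $(\pi, \pi')$. Each has a rotation $\xi$ with $U_{\pi'} \sim \xi\ol{U_\pi}$.
\item Each linked pair carries $\gtrsim m^3$ flags $(g, p, q)$, of which $\lesssim 1$ share any motion. In each of them, $g \in \Gamma$ has linear part in $\xi\Sigma_\pi$, and $\varphi(p, q) \neq \pm\xi$.
\end{itemize}
A flag is determined by its arrow and its linear part, so each arrow belongs to $\lesssim m$ flags. We call a set of flags \emph{dense} if it has $\gtrsim n^2m$ elements. The set of all flags is dense.

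\section{From blocks to a tight pair}\label{sec:global}

In this section, we finish the proof of Lemma \ref{lem:tight}. We pass to a dense subset of the flags a bounded number of times.

\subsection{A common radius}

By Cauchy--Schwarz, there is a piece $\pi_0 \subseteq P$ such that $\gtrsim J^2$ linked pairs involve a piece linked to $\pi_0$. Keep only these pairs. Every remaining $U_\pi$ is then $\sim$-equivalent to an isometric copy of $U_{\pi_0}$.

Let $\rho$ be the least side of a square whose block contains a remaining piece. That piece has $\gtrsim m$ points, so its near-group is covered by $\lesssim 1$ discs of radius $\rho$. The same therefore holds for every remaining $U_\pi$. Replace $U_\pi$ with $U_\pi[\rho] \sim U_\pi$, and split each piece into $\lesssim 1$ smaller pieces that lie in translates of it. The smaller pieces inherit $U_\pi$, $\Sigma_\pi$, and the rotations $\xi$.

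Now every piece has diameter at most $2\rho$. By \eqref{eqn:fat}, a disc of radius $O(\rho)$ meets $\lesssim 1$ pieces. In particular, each motion has $\lesssim 1$ flags at any given piece.

\subsection{A common near-group}

A \emph{double flag} is an ordered pair of flags $(g, p_1, q_1)$, $(g, p_2, q_2)$ with the same motion. Its \emph{type} is $(\zeta, \pi_1, \pi_1', \pi_2, \pi_2')$, where $\zeta$ is the linear part of $g$, $p_i \in \pi_i$, and $q_i \in \pi_i'$. Since $\abs{\Gamma} \lesssim nm^2$, any dense set of flags has $\gtrsim n^3 \approx J^3m^3$ double flags.

Given $\zeta$, $\pi_1$, and $\pi_1'$, the translation part of $g$ lies in $\pi_1' - \zeta\pi_1$. This set has $\lesssim m^2$ elements and diameter $O(\rho)$. So a type has $\lesssim m^2$ double flags. Also, once $\zeta$ and any three of the pieces are known, there are $\lesssim 1$ choices for the fourth.

\begin{claim}\label{claim:common}
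Any dense set of flags has a dense subset in which all pieces $\pi' \subseteq Q$ satisfy $U_{\pi'} \sim U'$, where $U'$ is the near-group of one fixed piece. The same holds for the pieces of $P$.
\end{claim}

\begin{proof}
There are $\lesssim J^3$ triples $(\pi_1, \pi_1', \pi_2')$. Each allows $\lesssim m$ values of $\zeta$, and $\lesssim 1$ types for each value. At least half of the double flags belong to triples having $\gtrsim m^3$ double flags. Fix such a triple. For $\gtrsim m$ values of $\zeta$, it extends to a type with $\gtrsim m^2$ double flags.

Such a type has $\gtrsim m^2$ distinct arrows $(p_2, q_2)$. Fixing a popular $p_2$, we find $\gtrsim m$ points of $\pi_2'$ in $\zeta p_2 + \pi_1' - \zeta\pi_1$. Hence $U_{\pi_2'} \prec U_{\pi_1'} + \zeta U_{\pi_1}$. So $V = U_{\pi_1'} + U_{\pi_2'}$ satisfies $\abs{V + \zeta U_{\pi_1}} \lesssim m^2$, that is, $\abs{V \wedge \zeta U_{\pi_1}} \gtrsim \abs{V}/m$. Summing over $\zeta$ with Lemma \ref{lem:rot} gives $\abs{V} \lesssim m + (m\abs{V})^{1/2}$. Thus $\abs{V} \lesssim m$, and $U_{\pi_1'} \sim U_{\pi_2'}$.

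This conclusion holds for $\gtrsim n^3$ double flags, and $\gtrsim n^2m$ of them share one $\pi_1'$. Their second flags form the required dense set. The argument for $P$ is symmetric.
\end{proof}

Apply Claim \ref{claim:common} on both sides, and split the pieces once more. We may now assume that each piece of $P$ lies in a translate of $U$ and each piece of $Q$ lies in a translate of $U'$. Here $U$ and $U'$ are near-groups of size $\approx m$ in the disc $\abs{z} \leq \rho$. Every rotation $\xi$ still in use satisfies $U' \sim \xi\ol{U}$. By Lemma \ref{lem:rot} there are $\lesssim 1$ such rotations, so we may keep only one $\xi$.

Discard motions with few flags, so that each remaining motion has $\gtrsim J$ flags. Some piece $\pi \subseteq P$ has $\gtrsim nm^2$ flags, and these involve $\gtrsim nm^2$ motions. Keep only these motions, with all their flags. The flags are still dense, and all linear parts now lie in the set $Z_0 = \xi\Sigma_\pi$ of size $\lesssim m$.

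\subsection{Large additive energy}

\begin{claim}\label{claim:energy}
Let $Q_1$ be the set of points $q$ occurring in a dense subset of the remaining flags. Then $E(Q_1) \gtrsim n^3$. The same holds for the points $p$.
\end{claim}

\begin{proof}
Each point is in $\lesssim nm$ flags, so we may discard flags until every piece of $Q$ in use contains $\gtrsim m$ points of $Q_1$. There are $\gtrsim J^3m$ types, and each $\zeta \in Z_0$ occurs in $\lesssim J^3$ of them. So $\gtrsim m$ rotations occur in $\gtrsim J^3$ types each. Fix such a $\zeta$.

By Cauchy--Schwarz, there are $\gtrsim J^4$ pairs of types $(\zeta, \pi_1, \pi_1', \pi_2, \pi_2')$ and $(\zeta, \pi_1, \pi_3', \pi_2, \pi_4')$. Each tuple $(\pi_1', \pi_2', \pi_3', \pi_4')$ arises $\lesssim J$ times, so there are $\gtrsim J^3$ such tuples. Every double flag satisfies $q_1 - q_2 = \zeta(p_1 - p_2)$. Thus for all points $y_i \in \pi_i'$, we have \[y_1 - y_2 - y_3 + y_4 \in W_\zeta := 8U' + \zeta(4U).\]

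Let $f(v)$ count solutions to $y_1 - y_2 - y_3 + y_4 = v$ in $Q_1$. We have shown that $\sum_{v \in W_\zeta} f(v) \gtrsim n^3m$. On the other hand, $W_\zeta$ lies in the disc $\abs{v} \leq 12\rho$, and the sum of $f$ over this disc is $\lesssim n^3m$. By dyadic pigeonholing, there is a set $V$ on which $f$ takes values in $[f_0, 2f_0)$, such that $f_0\abs{V} \approx n^3m$ and $\abs{V \cap W_\zeta} \gtrsim \abs{V}$ for $\gtrsim m$ rotations $\zeta \in Z_0$.

For these rotations, Cauchy--Schwarz gives \[E(V, \zeta U) \geq \frac{\abs{V \cap W_\zeta}^2\abs{U}^2}{\abs{W_\zeta + \zeta U}} \gtrsim \abs{V}^2.\] Lemma \ref{lem:rot} yields $m\abs{V}^2 \lesssim m^2\abs{V} + (m\abs{V})^{3/2}$, so $\abs{V} \lesssim m$. Since $f$ is largest at $0$, we get $E(Q_1) = f(0) \geq f_0 \gtrsim n^3$. The argument for $P$ is symmetric.
\end{proof}

\subsection{Proof of Lemma \ref{lem:tight}}

Apply Fact \ref{fact:decomp} to $Q$ with a new large parameter $t$. By Claim \ref{claim:energy}, fewer than half of the flags end in the remainder. So a dense set of flags ends in one translate of a near-group $A'$ with $\abs{A'} \approx n$. Repeating this for $P$, we may assume that these flags also start in one translate of a near-group $A$ with $\abs{A} \approx n$. They use $\gtrsim n^2$ arrows, which gives (ii).

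At least half of these flags belong to motions with $\gtrsim J$ flags, and each linear part occurs in at most $n^2$ flags. So $\approx m$ rotations $\zeta$ are linear parts of such motions. Taking differences of the arrows of one such motion gives $\abs{A \wedge \zeta^{-1}A'} \gtrsim J \approx n/m$. Thus $(A, A')$ is tight.

Finally, the flags start at $\gtrsim n$ points, so $\gtrsim J$ pieces contain $\gtrsim m$ of these points each. Hence $U \prec A[\rho]$ and $\cov(A, \rho) \gtrsim J$. The latter gives $\abs{A[\rho]} \lesssim m$, so $A[\rho] \sim U$. Likewise $A'[\rho] \sim U' \sim \xi\ol{U}$, which gives (i). \qed

\section{Extending the symmetry}\label{sec:extend}

In this section, we prove Lemma \ref{lem:extend}. The idea is that the growth of $\abs{A[r]}$ with $r$ is governed by how $Z$ is distributed on the unit circle. The mirror image of $(A, A')$ is tight for the same set $Z$, and this will force the intersection of the two pairs to grow equally fast.

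Write $A_r = A[r]$, $A_r' = A'[r]$, and $b(r) = \abs{A_r}$. All radii below are at least $\rho$, so $b(r) \gtrsim m$. We also have $b(2r) \lesssim b(r)$. Let $D_\zeta(X, X') = X \wedge \zeta^{-1}X'$. By Lemma \ref{lem:rot}, any near-groups with $\abs{X} \approx \abs{X'} \gtrsim m$ satisfy
\begin{equation}\label{eqn:most}
\abs{D_\zeta(X, X')} \lesssim \abs{X}/m \quad \text{for 99\% of } \zeta \in Z.
\end{equation}

\begin{claim}\label{claim:discs}
We have $\abs{A_r'} \approx b(r)$, and $\abs{D_\zeta(A_r, A_r')} \gtrsim b(r)/m$ for all $\zeta \in Z$.
\end{claim}

\begin{proof}
Let $D = D_\zeta(A, A')$. Then $D[r] \sim D_\zeta(A_r, A_r')$ and $\cov(D, r) \lesssim \min\{\cov(A, r), \cov(A', r)\}$. Since $\abs{D} \gtrsim n/m$, we get $\abs{D[r]} \gtrsim \max\{\abs{A_r}, \abs{A_r'}\}/m$. Summing over $\zeta$ with Lemma \ref{lem:rot} shows that this maximum is $\lesssim (\abs{A_r}\abs{A_r'})^{1/2}$.
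\end{proof}

\subsection{Rotations in short arcs}

\begin{lemma}\label{lem:graphs}
Let $\Lambda \subseteq \CC^2$ be a near-group whose elements have $\lesssim M$ distinct first coordinates. Let $I$ be a set of rotations such that for each $\zeta \in I$, at least $k \geq 3$ elements of $\Lambda$ have the form $(p, \zeta p)$. Then \[\abs{I} \lesssim \abs{\Lambda}^{1/2}k^{-1} + Mk^{-2} + 1.\]
\end{lemma}

\begin{proof}
Consider the $\approx \abs{\Lambda}$ lines $\ell_{pq}$ with $(p, q) \in 2\Lambda$. Each plane contains $\lesssim M$ of them. For $(p, q) \in \Lambda$ and $\zeta \in I$, the direct motion with linear part $\zeta$ that maps $p$ to $q$ is a $k$-rich point on $\ell_{pq}$. So there are at least $\abs{\Lambda}\abs{I}$ incidences with $k$-rich points. Summing Theorem \ref{thm:gk}(b) dyadically shows that there are $\lesssim \abs{\Lambda}^{3/2}k^{-1} + \abs{\Lambda}Mk^{-2} + \abs{\Lambda}$.
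\end{proof}

Given radii $r \leq R$ and a rotation $\zeta_0$, we will apply this to \[\Lambda(X, X') = \{(p, q) \in 2X \times 2X' \mid \abs{q - \zeta_0p} \leq 2r\},\] where $X$ and $X'$ are near-groups in the disc $\abs{z} \leq R$. This is a near-group for the same reason that $X[r]$ is. If $\abs{\zeta - \zeta_0} \leq r/R$, then it contains $(p, \zeta p)$ for all $p \in D_\zeta(X, X')$. Also, $\abs{\Lambda(A_R, A_R')} \lesssim b(R)b(r)$.

\begin{claim}\label{claim:upper}
Let $r \leq R$ and $x = b(R)/b(r) \lesssim m$. Then every arc of length $r/R$ contains $\lesssim mx^{-1/2}$ elements of $Z$.
\end{claim}

\begin{proof}
Take $\zeta_0$ in the arc, and apply Lemma \ref{lem:graphs} to $\Lambda(A_R, A_R')$ with $k \approx b(R)/m$ and $M = b(R)$. Since $b(R) \gtrsim xm$, we get the bound $mx^{-1/2} + m/x + 1$. If $k < 3$, then $x \lesssim 1$ and there is nothing to prove.
\end{proof}

After a small change in the radii, some arc attains this bound.

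\begin{claim}\label{claim:lower}
Let $t$ be a large parameter. Suppose that $r \leq r_1 \leq R_1 \leq R$ satisfy $b(r_1) \approx tb(r)$, $b(R) \approx tb(R_1)$, and $x = b(R)/b(r) \lesssim m$, with hidden factors independent of $t$. Let $Z_1$ contain at least half of $Z$. Then some arc of length $r_1/R_1$ contains $\gtrsim mx^{-1/2}$ elements of $Z_1 \cap Z$.
\end{claim}

\begin{proof}
Tile the plane with square cells of side $r$. The set $2A_R$ meets $\lesssim x$ cells, and $\lesssim x/t$ of these meet the disc $\abs{z} \leq R_1$. By Claim \ref{claim:discs} at radius $R$ and \eqref{eqn:most} at radius $r$, the set $D_\zeta(A_R, A_R')$ meets $\gtrsim x$ cells for 99\% of $\zeta \in Z$. So some cell outside that disc meets $D_\zeta(A_R, A_R')$ for all $\zeta$ in a set $Z_2 \subseteq Z_1 \cap Z$ of size $\gtrsim m$. We may assume that $Z_2$ lies in a quarter of the circle.

Let $z$ be a point of this cell. For $\zeta \in Z_2$, the point $\zeta z$ is within $2r$ of $2A_R'$. So the points $(\zeta_1 + \zeta_2)z$ with $\zeta_1, \zeta_2 \in Z_2$ lie in $\lesssim x$ cells. By Claim \ref{claim:upper}, an arc of length $r/r_1$ contains $\lesssim mt^{-1/2}$ elements of $Z$. Hence at least half of the pairs $(\zeta_1, \zeta_2)$ form an angle of at least $r/r_1$. For $\gtrsim m^2/x$ of these pairs, the points $(\zeta_1 + \zeta_2)z$ lie in one cell.

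Write such a pair as $e^{i(\beta \pm \alpha)}$, with $r/(2r_1) \leq \abs{\alpha} \leq \pi/4$. Its sum $2e^{i\beta}\cos\alpha$ is determined up to $O(r/R_1)$. This determines $\beta$ and $\abs{\alpha}$ up to $O(r_1/R_1)$. So all these pairs lie in $O(1)$ arcs of length $r_1/R_1$, and the claim follows.
\end{proof}

\subsection{Growth of the symmetric part}

Let $\sigma(z) = \xi\ol{z}$. This is an involution with $\sigma(\zeta z) = \zeta^{-1}\sigma(z)$ for every rotation $\zeta$. Define \[C_r = A_r \wedge \sigma A_r', \qquad V_r = A_r + \sigma A_r', \qquad c(r) = \abs{C_r}.\] Then $c$ is nondecreasing, $c(\rho) \approx m$ by condition (i), and $\abs{V_r} \approx b(r)^2/c(r)$.

\begin{claim}\label{claim:step}
If $r \leq R$ and $x = b(R)/b(r) \lesssim m$, then $c(R) \gtrsim xc(r)$.
\end{claim}

\begin{proof}
Let $t$ be a large parameter. The claim is trivial if $x \leq t^3$. Otherwise choose $r_1$ and $R_1$ as in Claim \ref{claim:lower}. Let $Z_1$ consist of those $\zeta \in Z$ that satisfy \eqref{eqn:most} for $(X, \sigma X)$ for each $X \in \{C_{r_1}, C_{R_1}, V_{R_1}\}$. We get a set $I \subseteq Z_1$ in an arc of length $r_1/R_1$, with $\abs{I} \gtrsim mx^{-1/2}$. From now on we absorb $t$ into the hidden factors. Since $c$ is nondecreasing, we may rename $r_1$ and $R_1$ as $r$ and $R$. Write $b = b(R)$, so that $b(r) \approx b/x$.

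For $\zeta \in I$, let $D = D_\zeta(A_R, A_R')$ and $\hat{D} = D_\zeta(\sigma A_R', \sigma A_R) = \sigma(\zeta D)$. Then \[D \wedge \hat{D} \sim D_\zeta(C_R, \sigma C_R) \quad \text{and} \quad D + \hat{D} \subseteq D_\zeta(V_R, \sigma V_R).\] Since $\zeta \in Z_1$, these sets have sizes $\lesssim c(R)/m$ and $\lesssim b^2/(c(R)m)$. By Claim \ref{claim:discs}, the product of their sizes is $\gtrsim b^2/m^2$. So both bounds are attained:
\begin{equation}\label{eqn:both}
\abs{D_\zeta(C_R, \sigma C_R)} \approx \frac{c(R)}{m} \quad \text{and} \quad \abs{D + \hat{D}} \approx \frac{b^2}{c(R)m}.
\end{equation}

Fix $\zeta_0 \in I$, and let $\Lambda = \Lambda(A_R, A_R')$ and $\hat{\Lambda} = \Lambda(\sigma A_R', \sigma A_R)$. Both have size $\lesssim b^2/x$. Consider the near-groups \[G_1 = \{(p, \zeta_0p) \mid p \in D_{\zeta_0}(C_R, \sigma C_R)\} \quad \text{and} \quad G_2 = C_r \times \sigma C_r.\] We have $G_1, G_2 \prec \Lambda \wedge \hat{\Lambda}$ and $\abs{G_1 \wedge G_2} \lesssim \abs{D_{\zeta_0}(C_r, \sigma C_r)} \lesssim c(r)/m$. By \eqref{eqn:both}, it follows that \[\abs{\Lambda \wedge \hat{\Lambda}} \gtrsim \abs{G_1 + G_2} \gtrsim c(R)c(r), \quad \text{so} \quad \abs{\Lambda + \hat{\Lambda}} \lesssim \frac{b^4}{x^2c(R)c(r)}.\]

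For every $\zeta \in I$, the near-group $\Lambda + \hat{\Lambda}$ contains $(p, \zeta p)$ for all $p \in D + \hat{D}$. Apply Lemma \ref{lem:graphs} with $M = \abs{V_R} \gtrsim xm$ and $k \approx M/m$. (If $k < 3$, then $x \lesssim 1$ and we are done.) This gives \[\frac{m}{x^{1/2}} \lesssim \frac{m}{x}\left(\frac{c(R)}{c(r)}\right)^{1/2} + \frac{m}{x} + 1.\] The first term on the right dominates, since $c(R) \geq c(r)$ and $x \lesssim m$. Rearranging proves the claim.
\end{proof}

\subsection{Proof of Lemma \ref{lem:extend}}

Choose radii $\rho = r_0 \leq \cdots \leq r_j$ with $b(r_{i + 1}) \lesssim mb(r_i)$ and $j = O(\log n/\log m)$, where $r_j$ is so large that $A_{r_j} = 2A$ and $A_{r_j}' = 2A'$. The ratio $c(r)/b(r)$ is $\approx 1$ at $r_0$. By Claim \ref{claim:step}, each step loses at most one fixed factor $m^{o(1)}$. The total loss is $m^{o(j)} = n^{o(1)}$. Therefore $\abs{A \wedge \sigma A'} \geq n^{1 - o(1)}$, and Ruzsa's covering lemma covers $A'$ with $n^{o(1)}$ translates of $\sigma A$. \qed

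\section{Completing the proof}\label{sec:conclusion}

We now prove Theorem \ref{thm:main}. In this section we take $m = n$, so the notation $\lesssim$, $\prec$, and $\sim$ hides factors of $n^{o(1)}$.

\subsection{Finding a grid}

A \emph{box} with data $(A, \xi)$ is a translate of $A \times \xi\ol{A}$, where $A$ is a near-group of size $\approx n$ and $\xi$ is a rotation. Lemmas \ref{lem:tight} and \ref{lem:extend} show that if $\cQ(\cL) = \omega(n^3\log\log n)$, then some box contains $\gtrsim n^2$ arrows of $\cL$ with $\varphi \neq \pm\xi$.

\begin{claim}\label{claim:greedy}
Under the same hypothesis, there are $\lesssim 1$ boxes and a set $\cL' \subseteq \cL$ with $\cQ(\cL') \geq \cQ(\cL)/5$, such that each $(p, q) \in \cL'$ lies in one of the boxes whose rotation is not $\pm\varphi(p, q)$.
\end{claim}

\begin{proof}
As long as the set $\cL_0$ of remaining arrows satisfies $\cQ(\cL_0) \geq \cQ(\cL)/4$, find such a box in $\cL_0$ and move its $\gtrsim n^2$ arrows to $\cL'$. The hidden factors are uniform in $\cL_0$, since we can apply the lemmas to the worst subset for each $n$. So the process stops after $\lesssim 1$ steps.

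For $k = k_0 + k_1$, we have $k(k - 1) \leq 2k_0(k_0 - 1) + 2k_1(k_1 - 1) + k$. Sum this over direct motions with at least two arrows. By Theorem \ref{thm:gk}(d), we get $\cQ(\cL) \leq 2\cQ(\cL_0) + 2\cQ(\cL') + O(n^3)$, and the claim follows.
\end{proof}

By Cauchy--Schwarz, $\cQ(\cP \times \cP) \geq (n^2 - n)^2/\abs{\Delta(\cP)} = \omega(n^3\log\log n)$. Apply Claim \ref{claim:greedy} to $\cP \times \cP$ with an arbitrary $\varphi$. Apply it again to the resulting set, now letting $\varphi(p, q)$ be the rotation of the first box assigned to $(p, q)$. Call the result $\cL''$. Finally, the set $\{(p, \ol{q}) \mid (p, q) \in \cL''\}$ has as many coincidences as $\cL''$, so some box contains $\gtrsim n^2$ of its arrows.

By pigeonholing, $\gtrsim n^2$ arrows of $\cP \times \cP$ lie simultaneously in translates of \[A \times \xi_1\ol{A}, \qquad A_2 \times \xi_2\ol{A_2}, \qquad A_3 \times \xi_3A_3,\] where $\xi_1 \neq \pm\xi_2$. These arrows have $\gtrsim n$ first coordinates, so $A \sim A_2 \sim A_3$. They also have $\gtrsim n$ second coordinates, so $\xi_1\ol{A} \sim \xi_2\ol{A} \sim \xi_3A$. After rotating the plane, we therefore have \[A \sim \ol{A} \quad \text{and} \quad A \sim \theta A \text{ for some rotation } \theta \neq \pm 1.\]

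Let $X_0 = \{z + \ol{z} \mid z \in A\} \subseteq \RR$ and $Y_0 = \{z - \ol{z} \mid z \in A\} \subseteq i\RR$. These are near-groups. We have $X_0 + Y_0 \prec A + \ol{A} \prec A$, and $X_0 + Y_0$ contains $z + z$ for every $z \in A$. So $A \sim X_0 + Y_0$.

Put $\lambda = \abs{\operatorname{Im}\theta} > 0$. Projecting the relation $\theta(X_0 + Y_0) \prec X_0 + Y_0$ onto the two axes gives $i\lambda Y_0 \prec X_0$ and $i\lambda X_0 \prec Y_0$. Hence $\abs{X_0} \approx \abs{Y_0} \approx n^{1/2}$, and $A$ is $\sim$-equivalent to the grid \[G = X_0 + i\lambda X_0.\] In particular, some translate $z_0 + G$ contains a set $\cP' \subseteq \cP$ of size $\gtrsim n$.

\subsection{Covering every point}

Let $W \subseteq \cP$ be maximal such that the translates $w + G$ with $w \in W$ are disjoint. Then $\cP \subseteq W + 2G$. To bound $\abs{W}$, we use the bipartite family of lines from Mathialagan's work \cite{Mat21}.

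\begin{claim}
We have $\abs{W} \lesssim 1$.
\end{claim}

\begin{proof}
Otherwise, for some fixed $0 < \delta < 1/2$ and infinitely many $n$, we can choose $W' \subseteq W$ of size $x = \lfloor n^\delta \rfloor$. Let $S = W' + G$ and $H = z_0 + 2G$. The pairs $(w + v, p + v)$ with $w \in W'$, $p \in \cP' \setminus \{w\}$, and $v \in G$ are distinct elements of $S \times H$, and their distances lie in $\Delta(\cP)$. There are $\gtrsim xn^2$ of them.

By Cauchy--Schwarz, there are $\gtrsim x^2n^3$ solutions to $\abs{s - h} = \abs{s' - h'} \neq 0$ with $s, s' \in S$ and $h, h' \in H$. Each gives a coincidence $(s, h')$, $(h, s')$ in \[\mathcal{M} = (S \times H) \cup (H \times S), \quad \text{where } \abs{\mathcal{M}} \approx xn^2.\]

Each point or plane is incident to at most $2\abs{H} \lesssim n$ of the corresponding lines. Consider a regulus. By Theorem \ref{thm:gk}(c), it contains at most six lines $\ell_{hs}$ for each $h \in H$, with at most two exceptional $h$. For an exceptional $h$, the midpoint $(h + s)/2$ lies in the section of the regulus by the plane $\CC \times \{0\}$, so $s$ lies on a curve of degree at most $2$. Such a curve contains $O(\abs{X_0})$ points of each translate of $G$, and hence $\lesssim xn^{1/2} \leq n$ points of $S$. The lines $\ell_{sh}$ are mirror images of the lines $\ell_{hs}$ and satisfy the same bounds.

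So each plane or regulus contains $\lesssim n$ lines, which is $o(\abs{\mathcal{M}}^{1/2})$. Theorem \ref{thm:gk}(a) gives $x^2n^3 \lesssim \cQ(\mathcal{M}) \lesssim x^{3/2}n^3$, a contradiction.
\end{proof}

Finally, let $X = (\operatorname{Re}W \cup \lambda^{-1}\operatorname{Im}W) + 2X_0$. Then $\cP \subseteq X \times \lambda X$ and \[\abs{X + X} \leq 4\abs{W}^2\abs{4X_0} \leq n^{1/2 + o(1)}.\] This proves Theorem \ref{thm:main}. \qed

\section{Additional proofs}\label{sec:additional}

\begin{proof}[Proof of Corollary \ref{cor:energy}]
We have $\abs{\cP + \cP} \leq \abs{X + X}^2 \leq n^{1 + o(1)}$, and $E(\cP) \geq n^4/\abs{\cP + \cP}$ by Cauchy--Schwarz.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:lines}]
The grid $X \times \lambda X$ is covered by $\abs{X}$ parallel lines and has at most $\abs{X}$ points on any line. Now suppose that a circle with center $z$ and radius $r$ contains $s$ points of $\cP$. Then at least $sn$ pairs in $(z + \cP) \times (\cP + \cP)$ are at distance $r$. By the theorem of Spencer, Szemer\'edi, and Trotter \cite{SST84}, a given positive distance occurs $O(M^{4/3})$ times among $M$ points. Corollary \ref{cor:energy} therefore gives $sn \leq n^{4/3 + o(1)}$.
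\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:expansion}]
If the bound fails along a sequence of sets $A$, then Corollary \ref{cor:energy} applies to $\cP = A \times A$ and gives $\abs{A + A} \leq \abs{A}^{1 + o(1)}$. Ruzsa's triangle inequality then gives $\abs{A - A} \leq \abs{A + A}^2/\abs{A} \leq \abs{A}^{1 + o(1)}$. This contradicts the hypothesis.
\end{proof}

\end{document}
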